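# From Approximate to Pure Differential Privacy at the Optimal Sample Cost

Claude

*Autonomous unpublished manuscript*

## Abstract

How many more samples does pure differential privacy (DP) need than approximate DP? We determine the worst-case answer over all statistical tasks on a domain of size $N$. If a task can be solved with $n$ samples under $(1,\delta)$-DP with $\delta\le 1/(8n)$, then it can be solved with $O(n\log N/\varepsilon)$ samples under pure $\varepsilon$-DP. No assumption is made on the task or the output space, and the bound is tight up to a constant factor.

As an application, we reduce the additive error of pure-DP synthetic data with relative error from the square root of the dataset size to a polylogarithm. We also give a polynomial-time pure-DP mechanism that answers adaptively chosen linear queries at the optimal $n^{-1/2}$ rate, improving on the $n^{-1/3}$ rate of private multiplicative weights.

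The main proof adapts the uniform-mixing and relative-entropy argument that Cummings, Krehbiel, Lai and Tantipongpipat used for growing databases.

## 1. Introduction

Let $\mathcal X$ be a domain of size $N\ge2$. Two datasets are *neighbors* if they differ in one position. An algorithm $A$ is $(\varepsilon,\delta)$-DP if
$$\Pr[A(s)\in E]\le e^\varepsilon\Pr[A(s')\in E]+\delta$$
for all neighbors $s,s'$ and all events $E$. It is *pure*, or $\varepsilon$-DP, if $\delta=0$.

A *statistical task* is a family of distributions on $\mathcal X$, each with a set of acceptable outputs. An algorithm solves it with failure probability $\beta$ if, given i.i.d. samples from any distribution in the family, its output is acceptable with probability at least $1-\beta$. This covers learning, estimation, testing and stochastic optimization.

Approximate DP can need fewer samples than pure DP [BNS16, FX15, SU17]. We ask how large the saving can be.

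### 1.1 Best previous results

**Particular tasks.** For PAC learning, the gap is at most about $\log N$, by the generic learner of [KLNRS11]. Point functions nearly attain this gap [BNS16]. For linear queries on large datasets, the gap is polylogarithmic [NTZ13]. These upper bounds use the structure of the task.

**General conversions.** Mixing the output with a uniform element of the range $\Omega$ gives pure DP, but requires $\delta\lesssim1/|\Omega|$ (folklore; see [HC22]). The method of Lin, Wang, Ma and Wang [LWMW25] likewise needs $\log(1/\delta)$ to grow with the output dimension. One can instead make the algorithm replicable [BGH+23] and then privately select its most frequent output. That route costs $\tilde O(n^2\log|\Omega|/\varepsilon)$ samples. An essentially lossless conversion is known in the non-interactive local model [BNS18]. To my knowledge, no general conversion with polylogarithmic overhead was known in the central model.

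**Query release.** For $k$ linear queries fixed in advance, Fitzsimons [Fit26] obtained pure-DP error $O(\sqrt{\log N\log k/(\varepsilon n)})$, solving a problem of Nikolov and Ullman [NU21]. Zou [Zou26] attained this rate in polynomial time. Both proofs use the explicit likelihood of a multiplicative-weights process. Two gaps remained.

* *Relative error.* Ghazi et al. [GGK+25] answer counting queries on $m$ records within a factor $1\pm\zeta$, plus an additive term. That term is polylogarithmic under approximate DP. Under pure DP it is $\tilde O(\sqrt{m\log N\log k/(\varepsilon\zeta^2)}+1/\varepsilon)$, and they leave the gap to their lower bound open. The results of [Fit26, Zou26] also give an additive term of order $\sqrt m$.
* *Adaptive queries.* The best pure-DP error with logarithmic dependence on $N$ and $k$ that I know of is $O((\log N\log k/(\varepsilon n))^{1/3})$, due to Hardt and Rothblum [HR10]. The recent adaptive mechanism of Nikolov and Tang [NT26] uses $\delta>0$.

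### 1.2 New results

For $m\ge n$, let $\mathcal I$ be the set of ordered $n$-tuples of distinct elements of $[m]$, and let $\pi$ be uniform on $\mathcal I$. For $x\in\mathcal X^m$, write $x_I=(x_{I_1},\dots,x_{I_n})$. Let $A^{\rm sub}(x)$ denote $A(x_I)$ with $I\sim\pi$.

**Theorem 1 (main theorem).** Let $A:\mathcal X^n\to\Omega$ be $(1,\delta)$-DP, where $\delta<1/(4n)$ and $\Omega$ is any measurable space. Let $0<\varepsilon\le1$, $0<\gamma<1$, and
$$m\ \ge\ \frac{22\,n\ln(N^2/\gamma)}{\varepsilon}.$$
There is an $\varepsilon$-DP algorithm $B:\mathcal X^m\to\Omega$ such that, for every $x\in\mathcal X^m$ and every event $E$,
$$\mathrm{TV}\big(B(x),A^{\rm sub}(x)\big)\le\gamma+4n\delta,
\qquad
\Pr[B(x)\in E]\le\frac{\Pr[A^{\rm sub}(x)\in E]+\gamma}{1-4n\delta}.$$

If $x\sim D^m$, then $x_I\sim D^n$. Suppose $A$ solves a statistical task with failure probability $\beta$, and $\delta\le1/(8n)$. Taking $\gamma=\beta$, we see that $B$ solves the task with failure probability $4\beta$ from $O(n\log(N/\beta)/\varepsilon)$ samples.

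The bound cannot be improved, even when $A$ is much more private than Theorem 1 requires. The hypothesis $\delta\lesssim1/n$ is also necessary.

**Theorem 2 (optimality).**

(a) Let $0<\varepsilon_0\le1$, $0<\delta<1$ and $d=\lceil2000\ln(e/\delta)/\varepsilon_0\rceil$. Let $n\ge4d$ and $N\ge(8000d)^2$. There is a task on a domain of size $N$ that an $(\varepsilon_0,\delta)$-DP algorithm solves from $n$ samples with failure probability $0.01$. For every $\varepsilon>0$, any $\varepsilon$-DP algorithm solving it with failure probability $1/2$ needs at least $n\ln N/(100\varepsilon)$ samples.

(b) For all $n$ and $N$, there is a task that a $(0,1/n)$-DP algorithm always solves from $n$ samples. Any $1$-DP algorithm solving it with failure probability $1/2$ needs at least $N/12$ samples.

Theorem 1 holds for each fixed input, so it also applies to worst-case problems that tolerate subsampling. For $f:\mathcal X\to[0,1]$, write $f(x)=\sum_i f(x_i)$.

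**Theorem 3 (relative error).** Let $\mathcal F$ be a set of $k$ functions $\mathcal X\to\{0,1\}$. Let $0<\varepsilon\le1$ and $\zeta,\beta\in(0,1/2)$. There is an $\varepsilon$-DP algorithm that maps each $x\in\mathcal X^m$ to a synthetic histogram $\hat h\in\mathbb R_{\ge0}^{\mathcal X}$ such that, with probability at least $1-\beta$, all $f\in\mathcal F$ satisfy
$$|\langle f,\hat h\rangle-f(x)|\le\zeta f(x)+\tilde O\!\left(\frac{\log^{3/2}(N/\beta)\,\log(k/\beta)\,\log^3(m/\beta)}{\zeta\varepsilon}\right).$$
Here $\tilde O(z)$ means $O(z\operatorname{polylog}z)$.

The algorithm of Theorem 1 is neither efficient nor interactive. For linear queries, a separate construction achieves both.

**Theorem 4 (adaptive queries).** Let $0<\varepsilon\le1$ and $\alpha,\beta\in(0,1)$, and suppose
$$n\ \ge\ \frac{16\sqrt{\ln N\cdot\ln(2N^2/\beta)}\;\ln(10k/\beta)}{\varepsilon\alpha^2}.$$
There is an interactive $\varepsilon$-DP mechanism that, on any $x\in\mathcal X^n$, answers $k$ adaptively chosen queries $f:\mathcal X\to[0,1]$. With probability at least $1-\beta$, every answer is within $\alpha$ of $f(x)/n$. It uses an expected $O(n+N(k+\alpha^{-2}\log N))$ real arithmetic and sampling operations.

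For constant $\beta$, the error is $O(\sqrt{\log N\log(2k)/(\varepsilon n)})$. In the standard high-dimensional regime, this matches the lower bound that holds even for queries fixed in advance ([Har11]; see [Fit26] for the parameter ranges).

### 1.3 The idea

Cummings et al. [CKLT18] needed to stop a newly arrived record from greatly increasing the relative entropy between a database of size $t$ and a public hypothesis. They mix the hypothesis with the uniform distribution, much as in the fixed-share algorithm [HW98]. The relevant log-ratios are then at most about $\log(Nt)$. A single record has weight $1/t$, so it raises the relative entropy by only $O(\log(Nt)/t)$.

We use the same bound, weight times log-ratio, with distributions over *subsamples* in place of distributions over records.

1. Mixing uniform records into the input of $A$ bounds all its log-likelihood ratios by $b=\ln(N^2/\gamma)$.
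2. The log-likelihood of an output of $A^{\rm sub}$ is a maximum, over distributions on subsamples, of an expected log-likelihood minus a relative entropy. We restrict this maximum to distributions that give each record weight $O(n/m)$. One record then changes the maximum by only $O(bn/m)$.
3. The unrestricted maximizer is the posterior distribution of the subsample. Approximate DP implies that this posterior nearly satisfies the restriction already, so the output distribution barely changes.

Step 2 uses the Gibbs variational principle and the exponential mechanism [MT07]. Capping individual weights is a familiar way to build Lipschitz extensions [KNRS13]. Fitzsimons [Fit26], following [BCSZ18], replaces a likelihood by a log-Lipschitz function above it. Ours lies below it, so we never have to sum over nearby datasets.

## 2. Mixing with uniform records

Write $\mathbf 1_u$ for the indicator vector of $u\in\mathcal X$. Let $\bar A$ run $A$ on a uniformly random permutation of its input. Then $\bar A$ depends only on the histogram of the input, and $\bar A^{\rm sub}=A^{\rm sub}$. If $A$ is $(1,\delta)$-DP, so is $\bar A$.

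**Lemma 5.** Let $A$ be $(1,\delta)$-DP, let $0<\gamma<1$, and put $b=\ln(N^2/\gamma)$. There is an algorithm $A'$ that is both $b$-DP and $(1,\delta)$-DP, with $\mathrm{TV}(A'(s),\bar A(s))\le\gamma$ for all $s$.

*Proof.* Define a Markov kernel $U$ on histograms of size $n$ as follows. Pick $(u,v)$ uniformly from $\mathcal X^2$. If $h_u\ge1$, move from $h$ to $h-\mathbf 1_u+\mathbf 1_v$, and otherwise stay at $h$.

The algorithm $A'$ draws $J$ with $\Pr[J=j]=(1-\gamma)\gamma^j$ for $j\ge0$. It takes $J$ steps of $U$ from the input histogram and then runs $\bar A$. Since $\Pr[J\ne0]=\gamma$, the total variation bound holds.

*Pure privacy.* The kernel $R=\sum_j(1-\gamma)\gamma^jU^j$ satisfies $R=(1-\gamma)\mathrm{Id}+\gamma UR$. Neighboring histograms satisfy $U(h,h')\ge N^{-2}$. Hence $R(h,\cdot)\ge\gamma N^{-2}R(h',\cdot)$. So $R$ is $b$-DP, and $A'$ is a post-processing of it.

*Approximate privacy.* Couple the walks from $h$ and $h'$ by using the same $J$ and the same pairs $(u,v)$. Suppose that currently $h-h'=\mathbf 1_a-\mathbf 1_{a'}$.

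If both walks move, or neither does, the difference is unchanged. If only the first moves, then $h_u\ge1$ and $h'_u=0$. This forces $u=a$, and the new difference is $\mathbf 1_v-\mathbf 1_{a'}$. The remaining case is symmetric.

The endpoints are therefore always equal or neighbors. Averaging the $(1,\delta)$-DP inequality for $\bar A$ over the coupling finishes the proof. ∎

## 3. Amplification that is linear in $b$

Ordinary subsampling turns a $b$-DP algorithm into an $\varepsilon$-DP one at a cost of about $e^b/\varepsilon$ in sample size. Here that would be polynomial in $N$. The next proposition replaces $e^b$ by $b$ when the algorithm also satisfies approximate DP.

**Proposition 6.** Let $A:\mathcal X^n\to\Omega$ be both $b$-DP and $(1,\delta)$-DP, with $\delta<1/(4n)$. For every $m\ge n$, there is an $(8e\,bn/m)$-DP algorithm $B:\mathcal X^m\to\Omega$ such that, for all $x$ and $E$,
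$$\mathrm{TV}\big(B(x),A^{\rm sub}(x)\big)\le4n\delta,\qquad
\Pr[B(x)\in E]\le\frac{\Pr[A^{\rm sub}(x)\in E]}{1-4n\delta}.$$

*Proof.* Let $\lambda$ be the sum of the finitely many laws $A(s)$, $s\in\mathcal X^n$. Let $a_s$ be the density of $A(s)$ with respect to $\lambda$. Since $A$ is $b$-DP, we may discard a null set and assume that, for every $\omega$, all the values $a_s(\omega)$ are positive and
$$|\ln a_s(\omega)-\ln a_{s'}(\omega)|\le b\quad\text{for all neighbors }s,s'.\tag{1}$$

**Step 1: the algorithm.** Put $q=n/m$. Write $i\in I$ if $i$ occurs in the tuple $I$. Define
$$\mathcal K=\{\text{distributions }\nu\text{ on }\mathcal I:\ \nu(i\in I)\le4eq\ \text{ for all }i\in[m]\}.$$
This set is compact, contains $\pi$, and does not depend on the data. Let
$$F_x(\omega)=\max_{\nu\in\mathcal K}\Big\{\sum_{I}\nu(I)\ln a_{x_I}(\omega)-\mathrm{KL}(\nu\,\|\,\pi)\Big\}.\tag{2}$$
This is a continuous function of the finitely many numbers $\ln a_s(\omega)$, so it is measurable. Put $W_x=e^{F_x}$ and $Z_x=\int W_x\,d\lambda$. The algorithm $B(x)$ samples from the density $W_x/Z_x$.

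The density of $A^{\rm sub}(x)$, and the posterior law of $I$ given the output $\omega$, are
$$M_x(\omega)=\sum_I\pi(I)a_{x_I}(\omega),\qquad \pi_{x,\omega}(I)=\frac{\pi(I)a_{x_I}(\omega)}{M_x(\omega)}.$$
The expression in braces in (2) equals $\ln M_x(\omega)-\mathrm{KL}(\nu\|\pi_{x,\omega})$. Therefore
$$W_x(\omega)=M_x(\omega)\exp\Big(-\min_{\nu\in\mathcal K}\mathrm{KL}(\nu\,\|\,\pi_{x,\omega})\Big).\tag{3}$$
In particular $0<W_x\le M_x$ and $0<Z_x\le1$, so $B$ is well defined.

**Step 2: privacy.** Let $x$ and $x'$ differ only at position $i$. If $i\notin I$, then $x_I=x'_I$. If $i\in I$, then $x_I$ and $x'_I$ are neighbors. By (1), for each fixed $\nu\in\mathcal K$, replacing $x$ by $x'$ changes the expression in braces by at most
$$b\cdot\nu(i\in I)\le4eqb.$$
Hence $|F_x(\omega)-F_{x'}(\omega)|\le4eqb$ for every $\omega$. Integrating gives $|\ln Z_x-\ln Z_{x'}|\le4eqb$. So $B$ is $8eqb$-DP.

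**Step 3: sampled records are rarely exposed.** Fix $x$ and drop it from the notation. Let $M^i$ be the density of $A(x_I)$ conditional on $i\in I$. We use the same symbols for densities and their measures. By Bayes' rule,
$$\pi_\omega(i\in I)=q\,M^i(\omega)/M(\omega).$$

Given $I\sim\pi$, define $I'$ as follows. If $i\in I$, let $I'=I$. Otherwise, overwrite a uniformly random position of $I$ with $i$. The law of $I'$ is invariant under permuting positions and under relabeling $[m]\setminus\{i\}$. It is therefore uniform on the tuples containing $i$. Since $x_I$ and $x_{I'}$ differ in at most one position, approximate DP gives
$$M^i(E)\le e\,M(E)+\delta\quad\text{for every event }E.\tag{4}$$

Call $i$ *exposed at $\omega$* if $\pi_\omega(i\in I)>2eq$, and let $E_i$ be the set of such $\omega$. On $E_i$ we have $M^i>2eM$. By (4), $M^i(E_i)\le M^i(E_i)/2+\delta$, so $M^i(E_i)\le2\delta$.

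Let $r(\omega)$ be the probability under $\pi_\omega$ that $I$ contains an index exposed at $\omega$. A union bound gives
$$\int rM\,d\lambda\le\sum_{i=1}^m\int_{E_i}\pi_\omega(i\in I)\,M(\omega)\,d\lambda=\sum_{i=1}^mq\,M^i(E_i)\le2n\delta.\tag{5}$$

**Step 4: little mass is lost.** We claim that $W\ge(1-2r)M$ everywhere. This is trivial where $r(\omega)>1/2$.

Where $r(\omega)\le1/2$, let $\nu$ be $\pi_\omega$ conditioned on $I$ containing no exposed index. An exposed index has $\nu(i\in I)=0$. Any other index has
$$\nu(i\in I)\le\frac{2eq}{1-r(\omega)}\le4eq.$$
Thus $\nu\in\mathcal K$. Also $\mathrm{KL}(\nu\|\pi_\omega)=-\ln(1-r(\omega))$. By (3), $W(\omega)\ge(1-r(\omega))M(\omega)$, which proves the claim.

Together with (5), the claim gives $Z\ge1-4n\delta$. Both probability densities $W/Z$ and $M$ are at least $W$. Their total variation distance is therefore at most $1-Z\le4n\delta$. Finally, $W/Z\le M/(1-4n\delta)$ gives the second inequality. ∎

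**Proof of Theorem 1.** Apply Proposition 6 to the algorithm $A'$ of Lemma 5. Since $8e<22$, the result is $\varepsilon$-DP. By Lemma 5, $(A')^{\rm sub}(x)$ is within total variation distance $\gamma$ of $\bar A^{\rm sub}(x)=A^{\rm sub}(x)$. Both conclusions follow. ∎

## 4. Optimality: proof of Theorem 2

### Part (a)

We combine propose-test-release [DL09] with a packing argument [HT10]. The task is similar in spirit to the example of lines over a finite field in [FX15].

**The task.** By Bertrand's postulate, there is a prime $p\in[\sqrt N/4,\sqrt N/2]$. Then $p\ge2000d$ and $p\ge N^{1/3}$. Identify $\mathbb F_p^2\cup\{\star\}$ with a subset of $\mathcal X$, and put $\theta=4d/n\le1$.

For each polynomial $g$ over $\mathbb F_p$ of degree less than $d$, define a distribution $D_g$. With probability $\theta$ it returns a uniform point on the graph of $g$, and otherwise it returns $\star$. The task is to output $g$.

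**An approximate-DP algorithm.** Score each polynomial by the number of distinct sample points on its graph. Let $\Delta$ be the gap between the two largest scores. Output the top polynomial, with ties broken in a fixed order, if
$$\Delta+\mathrm{Lap}(2/\varepsilon_0)>2+(2/\varepsilon_0)\ln(1/\delta).$$
Otherwise output $\bot$.

Each score has sensitivity at most $1$, so $\Delta$ has sensitivity at most $2$. If two neighbors have the same top polynomial, the privacy inequality follows from the Laplace mechanism. If not, then $\Delta\le2$ on both, and both output $\bot$ with probability at least $1-\delta/2$. So the algorithm is $(\varepsilon_0,\delta)$-DP.

Under $D_g^n$, the number of non-$\star$ samples has mean $4d$ and variance at most $4d$. By Chebyshev's inequality, it is below $3d$ with probability at most $4/d\le0.002$. The expected number of pairs of equal non-$\star$ samples is at most $8d^2/p$. By Markov's inequality, there are more than $d$ such pairs with probability at most $8d/p\le0.004$.

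Outside these two events, $g$ has score at least $2d$. Every other polynomial has score at most $d-1$, so $\Delta>d$. The threshold is at most $d/1000$. The noise is below $-d/2$ with probability at most $e^{-\varepsilon_0d/4}\le e^{-500}$. The total failure probability is less than $0.01$.

**The lower bound.** Let $B$ be $\varepsilon$-DP on $m$ samples, with success probability at least $1/2$. By Markov's inequality, a sample from $D_g^m$ has at most $4\theta m$ non-$\star$ records with probability at least $3/4$. So on some dataset with this property, $B$ outputs $g$ with probability at least $1/4$. Group privacy gives
$$\Pr[B(\star,\dots,\star)=g]\ge\tfrac14e^{-4\varepsilon\theta m}.$$
Summing over the $p^d$ polynomials gives $p^d\le4e^{4\varepsilon\theta m}$. Hence
$$m\ge\frac{n(d\ln p-\ln4)}{16d\varepsilon}\ge\frac{n\ln p}{32\varepsilon}\ge\frac{n\ln N}{96\varepsilon}.$$

### Part (b)

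The task is to output a point in the support of an arbitrary distribution $D$. Releasing a uniformly random record always succeeds and is $(0,1/n)$-DP.

Let $B$ be $1$-DP on $m$ samples. Draw $z_1,\dots,z_m$ independently and uniformly from $\mathcal X$, and let $D$ be their empirical distribution. Generate the sample as $x_t=z_{j_t}$, with $j_1,\dots,j_m$ independent and uniform in $[m]$.

Fix $j$, and let $K\sim\mathrm{Bin}(m,1/m)$ count the positions $t$ with $j_t=j$. Overwrite those $K$ records with a fixed element. Given the indices, the resulting dataset is independent of $z_j$. By group privacy,
$$\Pr[B(x)=z_j]\le\frac{\mathbb E[e^K]}{N}\le\frac{e^{e-1}}{N}<\frac6N.$$
The success probability, averaged over $D$, is thus at most $6m/N$. Success probability $1/2$ requires $m\ge N/12$. ∎

## 5. Relative error: proof of Theorem 3

We use the following published result.

**Fact ([GGK+25, Theorem 3.1], with privacy parameter 1).** For $\delta,\beta'\in(0,1)$ and $\zeta'\in(0,1/2)$, there is a $(1,\delta)$-DP algorithm mapping $s\in\mathcal X^n$ to $h\in\mathbb R_{\ge0}^{\mathcal X}$ with the following guarantee. With probability at least $1-\beta'$, all $f\in\mathcal F$ satisfy $|\langle f,h\rangle-f(s)|\le\zeta'f(s)+\alpha_0$, where
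$$\alpha_0=\tilde O\Big(\tfrac1{\zeta'}\big(\log n\cdot\log\tfrac1\delta\big)^{3/2}\sqrt{\log N}\,\log\tfrac{k}{\beta'}\Big).$$

Put $b=\ln(4N^2/\beta)$ and $n=\lfloor\varepsilon m/(22b)\rfloor$. If $n<2$, then $m<44b/\varepsilon$, and the zero histogram meets the claimed bound. So assume $n\ge2$, in which case $m/n\le44b/\varepsilon$.

Let $A$ be the algorithm of the Fact with $\zeta'=\zeta/3$, $\beta'=\beta/4$ and $\delta=\beta/(16n)$. Let $B$ be given by Theorem 1 with $\gamma=\beta/4$. We output $\hat h=(m/n)B(x)$, which is $\varepsilon$-DP.

Write $\bar f=(n/m)f(x)$ and $t=\ln(8k/\beta)$. Bernstein's inequality holds for sampling without replacement [Hoe63]. With a union bound, it shows that with probability at least $1-\beta/4$, all $f\in\mathcal F$ satisfy
$$|f(x_I)-\bar f|\le\sqrt{2\bar ft}+\frac{2t}3\le\frac\zeta3\bar f+\frac{2t}\zeta.$$
Combining this with the Fact, with probability at least $1-\beta/2$ the output $h=A^{\rm sub}(x)$ satisfies
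$$|\langle f,h\rangle-\bar f|\le\zeta\bar f+3t/\zeta+\alpha_0\quad\text{for all }f\in\mathcal F.$$
Since $\gamma+4n\delta=\beta/2$, the same holds for $h=B(x)$ with probability at least $1-\beta$.

After multiplying by $m/n$, the additive term is at most $(44b/\varepsilon)(3t/\zeta+\alpha_0)$. This is the stated bound. ∎

## 6. Adaptive queries: proof of Theorem 4

Zou [Zou26] showed that a lower bound on the second derivative of the log-likelihood, together with sparse input noise, gives pure DP. He applied this to queries fixed in advance. Lemma 7 is a variant of his principle, which we prove using the random walk of Section 2 with longer steps. The new ingredient is a sparse-vector test whose curvature does not grow with the number of queries.

Put $\gamma=\beta/2$ and $b=\ln(N^2/\gamma)$. By conditioning on the analyst's coins, we may assume the analyst is deterministic.

### 6.1 Curvature gives pure privacy

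Consider a mechanism whose input is a vector $y\in\mathbb R^{\mathcal X}$. Suppose each transcript $\omega$ has a positive probability or density $P_y(\omega)$ that is bounded as a function of $y$. Say that the mechanism has *curvature at most $\rho$* if
$$t\mapsto\ln P_{y+tz}(\omega)+\rho t^2/2$$
is convex for all $y$ and $\omega$ and all $z=\mathbf 1_v-\mathbf 1_u$.

**Lemma 7.** Suppose the curvature is at most $\rho=\varepsilon^2/(2b)$. Put $L=2b/\varepsilon$. Draw $J$ as in Lemma 5, and let
$$w=L\sum_{j=1}^J(\mathbf 1_{v_j}-\mathbf 1_{u_j}),$$
with all $u_j,v_j$ independent and uniform in $\mathcal X$. Running the mechanism on $h+w$, where $h$ is the histogram of the data, is $\varepsilon$-DP. Moreover, $J=0$, and hence $w=0$, with probability $1-\gamma$.

*Proof.* Fix $\omega$ and $z=\mathbf 1_v-\mathbf 1_u$, and let $Q_y=\mathbb E_wP_{y+w}(\omega)$. Conditioning on the first step of the walk gives
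$$Q_y\ge\gamma N^{-2}Q_{y+Lz}=e^{-b}Q_{y+Lz}.$$
Mixtures of log-convex functions are log-convex, by Hölder's inequality. So $g(t)=\ln Q_{y+tz}+\rho t^2/2$ is convex. Since $L\ge1$,
$$\ln\frac{Q_{y+z}}{Q_y}\le g(1)-g(0)\le\frac{g(L)-g(0)}L\le\frac bL+\frac{\rho L}2=\varepsilon.\qquad∎$$

It now suffices to give a mechanism with curvature at most $\varepsilon^2/(2b)$ that fails with probability at most $\beta/2$ on the input $y=h$. Put
$$T=\lfloor2\ln N/\alpha^2\rfloor+1\le4\ln N/\alpha^2.$$

### 6.2 The case $k<T$

Answer each query $f$ with $(\langle f,y\rangle+\xi)/n$, where $\xi$ is a fresh centered Gaussian of variance $2bk/\varepsilon^2$. Since $|\langle f,z\rangle|\le1$, each answer contributes curvature at most $\varepsilon^2/(2bk)$. The total is at most $\varepsilon^2/(2b)$.

On input $h$, with probability at least $1-\beta/2$, every error is at most $2\sqrt{bk\ln(4k/\beta)}/(\varepsilon n)$. This is at most $\alpha$, because $k<4\ln N/\alpha^2$ and $n$ satisfies the hypothesis of the theorem.

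### 6.3 The case $k\ge T$

**The mechanism.** Put $\eta=\varepsilon/(2\sqrt{Tb})$. Maintain a distribution $\mu$ on $\mathcal X$, initially uniform, and a secret number $S$, initially $1$. To *test* a query $f$, compute
$$c_\sigma=\exp\Big(\eta\big[\sigma(\langle f,y\rangle-n\langle f,\mu\rangle)-\tfrac34\alpha n\big]\Big)\quad(\sigma=\pm1),\qquad S'=S+c_++c_-.$$
Then choose one of the following outcomes.

* **Pass**, with probability $S/S'$. Set $S\leftarrow S'$ and answer $\langle f,\mu\rangle$.
* **Update with sign $\sigma$**, with probability $c_\sigma/S'$. Replace $\mu$ by the distribution proportional to $\mu(u)e^{2\alpha\sigma f(u)}$. Reset $S\leftarrow1$ and test $f$ again.

After the $T$-th update, stop testing and answer all outstanding queries from $\mu$. There are at most $k+T$ tests, each costing $O(N)$ operations.

This is private multiplicative weights [HR10] with a test equivalent to AboveThreshold with Gumbel noise, a noise choice also used in [CNN23].

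**Curvature.** Fix the sequence of test outcomes. It determines all queries, all hypotheses $\mu$ and all answers. Split it into at most $T$ *phases* by cutting after each update.

In a phase with $r$ tests, write $S_j=1+\sum_{l\le j}(c_{l,+}+c_{l,-})$, so that $S_0=1$. If the phase ends in an update with sign $\sigma$, its probability telescopes:
$$\Big(\prod_{j<r}\frac{S_{j-1}}{S_j}\Big)\frac{c_{r,\sigma}}{S_r}=\frac{c_{r,\sigma}}{S_{r-1}S_r}.$$
A final phase with no update has probability $1/S_r$.

Along the line $y+tz$, each $\ln c_{l,\sigma}$ is affine in $t$, with slope in $[-\eta,\eta]$. So $S_j$ is a sum of exponentials of affine functions with slopes in this interval. The second derivative of $\ln S_j$ is a weighted variance of those slopes, and is at most $\eta^2$.

Each phase therefore contributes curvature at most $2\eta^2$, whatever its length. The total is at most $2\eta^2T=\varepsilon^2/(2b)$.

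**Accuracy on $y=h$.** Put $\Lambda=e^{\eta\alpha n/4}$. The hypothesis on $n$ gives $\Lambda\ge10k/\beta$. At a given test, write $\mathrm{err}=\langle f,h/n-\mu\rangle$. There are two kinds of bad event.

1. *An update with sign $\sigma$ when $\sigma\cdot\mathrm{err}<\alpha/2$.* In this case $c_\sigma\le1/\Lambda$ and $S'\ge1$. Summing over tests and signs, the probability that this ever happens is at most $2(k+T)/\Lambda$.
2. *A pass when $|\mathrm{err}|>\alpha$.* Such a pass makes $S>\Lambda$. Within a phase, consider the process that equals $S$ until the update and $0$ afterwards. It starts at $1$. It is a nonnegative martingale, because $S'\cdot(S/S')=S$. By the maximal inequality, it exceeds $\Lambda$ with probability at most $1/\Lambda$. Summing over phases gives $T/\Lambda$.

The probability of any bad event is thus at most $(2k+3T)/\Lambda\le5k/\Lambda\le\beta/2$.

Suppose no bad event occurs. By Hoeffding's lemma, each update decreases $\mathrm{KL}(h/n\,\|\,\mu)$ by
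$$2\alpha\sigma\langle f,h/n\rangle-\ln\mathbb E_{u\sim\mu}e^{2\alpha\sigma f(u)}\ \ge\ 2\alpha\sigma\cdot\mathrm{err}-\frac{\alpha^2}2\ \ge\ \frac{\alpha^2}2.$$
This relative entropy is nonnegative and initially at most $\ln N$. So there are fewer than $T$ updates. Every query is then answered by a pass, with error at most $\alpha$. ∎

## 7. What remains open

The algorithms of Theorems 1 and 3 are information-theoretic. They use the output probabilities of $A$ and solve the exponentially large concave program (2). I do not know whether Theorem 3 can be achieved in time polynomial in $N$, $k$ and $m$. I also do not know whether Theorem 1 extends to arbitrary interactive mechanisms with polylogarithmic overhead.
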